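\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Sp{{\mathbb S}}
\newcommand\cB{{\mathcal B}}
\renewcommand\Re{\operatorname{Re}}

\title{Berezin Kernels and Strichartz Inequalities:\\
Asymptotically Sharp Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best constants in all admissible Strichartz inequalities
for the Schr\"odinger group on $\R^d$, including the Keel--Tao endpoint,
up to a factor $1+O((\log d/d)^{2/3})$. Gaussians attain them to this
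accuracy. The same holds for Foschi's functions on the light cone. This
proves the conjectures of Foschi, Hundertmark--Zharnitsky and Gon\c calves
in their asymptotic form as $d\to\infty$.
\end{abstract}

\section{Introduction}

Fourier restriction to a quadric is of special interest when the quadric
has a large symmetry group, since the extremal functions are then expected
to be the coherent states of that group. For the paraboloid the relevant
inequalities are the Strichartz estimates \cite{St,KT}
\begin{equation}\label{e:Str}
 \bigg(\int_\R\|e^{it\Delta}f\|_r^q\,dt\bigg)^{1/q}\le S_d(q)\,\|f\|_2,
 \qquad \frac2q+\frac dr=\frac d2,\quad 2\le q<\infty .
\end{equation}
Here $d\ge3$ and $S_d(q)$ denotes the best constant. The coherent states
are the Gaussians, for which the quotient of the two norms is the number
$G_d(q)$ given by
\begin{equation}\label{e:Gauss}
 G_d(q)^q=\tfrac12\,(r/2)^{-2/(r-2)} .
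\end{equation}

The equality $S_d(q)=G_d(q)$ was conjectured for $q=r$ by Hundertmark and
Zharnitsky \cite{HZ}, and for all admissible pairs by Gon\c calves
\cite{Go}. Foschi \cite{Fo} made the corresponding conjecture for the cone.
The cases $(d,q,r)=(1,6,6)$, $(2,4,4)$ and $(1,8,4)$ were proved in
\cite{Fo,HZ,BBCH,Ca}, by methods which need even exponents. For $q=r$ and
arbitrary $d$, maximizers exist \cite{Sh} and Gaussians are local
maximizers \cite{GN}. On the other hand, Gon\c calves, Negro and Oliveira e
Silva \cite{GNO} recently disproved the mixed-norm conjecture in certain
ranges of exponents. For $d\ge3$ we know of no published value of
$S_d(q)$, and of no upper bound asymptotic to \eqref{e:Gauss}. Keeping
track of constants in the classical proof for $q=r$ misses $G_d(q)^q$ by a
factor tending to $e/2$ (Example~\ref{ex:Stein}).

In this paper we close that gap in high dimensions. Put
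\[ \eta_d:=(\log d/d)^{2/3}. \]
Our main result (Theorem~\ref{t:main}) is that, for all sufficiently large
$d$ and all $2\le q<\infty$,
\begin{equation}\label{e:main}
 \frac1{2e}\le G_d(q)^q\le S_d(q)^q\le\frac1{2e}\,e^{5\eta_d}.
\end{equation}
Thus $S_d(q)/G_d(q)\to1$ uniformly along the whole admissible line. In
particular, the Keel--Tao constant $S_d(2)$ converges to $(2e)^{-1/2}$.

We stress that \eqref{e:main} falls short of the equality $S_d(q)=G_d(q)$
in a fixed dimension, which we do not prove. It settles the asymptotic form
of the conjectures, for arbitrary data. It holds equally for the operators
$\sum_j\pm\partial_j^2$ of indefinite signature, for which Gaussians are
known not to be maximizers when $q=r$ \cite{COS}.

The plan of the proof resembles a construction of Engli\v s and Upmeier \cite{EU}. They
deform a restriction operator by means of a Berezin kernel depending on a
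parameter $\nu$, decompose the resulting integral along the fibres of an
invariant retraction, and study it as $\nu\to\infty$. We treat restriction
to the paraboloid in a loosely similar way, using the retraction of space-time onto
the time axis, although no theorem of \cite{EU} is needed. For large $\nu$
the norm of the deformed operator is governed by a single fibre, where
Beckner's inequality \cite{Be} gives its exponential order. The undeformed
operator corresponds to $\nu=1$, and is recovered by the three lines
theorem.

The analytic family itself is, up to normalization, that of Stein and
Strichartz \cite{Ste,St}, and the summation in Proposition~\ref{p:far} is
that of Keel and Tao \cite{KT}. The new point is to work in the range
$1\ll\nu\ll d$. There Beckner's constant has no quadratic error term, and
every loss which is polynomial in $d$ disappears on taking the $\nu$-th
root.

Section~\ref{s:main} contains the proof of \eqref{e:main}. The cone and the
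hyperboloid are treated in Section~\ref{s:cone}. Section~\ref{s:ex} gives
some examples, among them the sphere.

\section{Preliminaries}

Let $\Delta=\sum_{j=1}^d\pm\partial_j^2$, with any choice of signs, and
$U(t)=e^{it\Delta}$. The letter $C$, and the constants implied by
$O(\cdot)$, are \emph{absolute}: they do not depend on $d$, $\nu$ or $q$.
We parametrize Lebesgue exponents by
\[ \frac1{a(\mu)}=\frac12+\frac\mu d,\qquad 0\le\mu\le\frac d2, \]
and for functions $F(t,x)$ on $\R\times\R^d$ we write
\[ \|F\|_{(\mu)}=\bigg(\int_\R\|F(t)\|_{a(\mu)}^2\,dt\bigg)^{1/2}. \]
A \emph{step function} is a finite sum of terms $\mathbf 1_I(t)f(x)$, where
$I$ is a bounded interval and $f$ is an integrable simple function. By
duality and density, $S_d(2)$ is the best constant in
\begin{equation}\label{e:dual}
 \Big\|\int U(-s)F(s)\,ds\Big\|_2\le S_d(2)\,\|F\|_{(1)}
\end{equation}
for step functions $F$.

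We use the Riesz--Thorin theorem for mixed norms \cite{BP}, and the
following two sharp inequalities. The first is due to Beckner \cite{Be}: if
$1\le a\le2$ and $\hat f(y)=\int e^{-2\pi ix\cdot y}f(x)\,dx$, then
\begin{equation}\label{e:Beck}
 \|\hat f\|_{a'}\le A^d\|f\|_a,\qquad A^2=a^{1/a}/(a')^{1/a'} .
\end{equation}
The second is due to Lieb \cite{Li}: if $0<\alpha<1$, $q=2/(1-\alpha)$ and
$w(v)=\int_\R e^{ikv}\phi(k)\,dk$, then
\begin{equation}\label{e:Lieb}
 \|w\|_{L^q(\R)}^2\le2\pi\,\ell(\alpha)\int_\R|k|^\alpha|\phi(k)|^2\,dk,
 \qquad
 \ell(\alpha)=(2\pi)^{-\alpha}
 \frac{\Gamma(\frac{1-\alpha}2)}{\Gamma(\frac{1+\alpha}2)} .
\end{equation}

\begin{lemma}\label{l:fibre}
For $0\le\mu\le d/2$ and $t\ne0$,
\[ \|U(t)f\|_{a(\mu)'}\le\beta(\mu)\,|t|^{-\mu}\|f\|_{a(\mu)},\qquad
 \beta(\mu):=(2\pi e)^{-\mu}\exp\frac{4\mu^3}{3d^2}. \]
\end{lemma}

\begin{proof}
Up to multiplications by unimodular functions and reflections of the
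coordinates, $U(t)$ is the map
$f\mapsto(4\pi|t|)^{-d/2}\hat f(\cdot/4\pi t)$. By \eqref{e:Beck}, its norm
from $L^{a(\mu)}$ to $L^{a(\mu)'}$ is at most $(4\pi|t|)^{-\mu}A^d$. With
$\varepsilon=2\mu/d$ we have
\begin{align*}
 \log A^2&=\varepsilon\log2-\tfrac12\big[(1+\varepsilon)\log(1+\varepsilon)
  -(1-\varepsilon)\log(1-\varepsilon)\big]\\
 &=-\varepsilon\log\frac e2
  +\frac12\sum_{k\ge1}\frac{\varepsilon^{2k+1}}{k(2k+1)} .
\end{align*}
At $\varepsilon=1$ we have $A=1$, so the last term then equals
$1-\log2<\frac13$. Hence it is at most $\varepsilon^3/3$ on $[0,1]$, and
$A^d\le(e/2)^{-\mu}e^{d\varepsilon^3/6}$.
\end{proof}

Taking $\mu=\frac12$, where $\beta(\frac12)<1$, and using the
one-dimensional Hardy--Littlewood--Sobolev inequality, we obtain a
non-endpoint estimate with an absolute constant:
\begin{align}
 \Big\|\int U(-s)H(s)\,ds\Big\|_2^2
 &\le\iint\frac{\|H(s)\|_{a(1/2)}\|H(t)\|_{a(1/2)}}{|t-s|^{1/2}}\,ds\,dt
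 \notag\\
 &\le C\bigg(\int\|H(s)\|_{a(1/2)}^{4/3}\,ds\bigg)^{3/2}. \label{e:L4}
\end{align}

\begin{lemma}\label{l:red}
For $2\le q<\infty$ we have
$\frac1{2e}\le G_d(q)^q\le S_d(q)^q\le S_d(2)^2$.
\end{lemma}

\begin{proof}
For $f=\pi^{-d/4}e^{-|x|^2/2}$ one has
\[ |U(t)f|^2=\big(\pi(1+4t^2)\big)^{-d/2}e^{-|x|^2/(1+4t^2)} . \]
Put $p=r/2$. Since $q/r=2/(d(p-1))$, it follows that
\[ \|U(t)f\|_r^q=\frac{p^{-1/(p-1)}}{\pi(1+4t^2)} . \]
Integration in $t$ gives \eqref{e:Gauss}, and $\log p\le p-1$ gives the
first inequality. The second is trivial. For the third, let $\|f\|_2=1$ and
$r_*=2d/(d-2)$. Then $\frac1r=(1-\frac2q)\frac12+\frac2q\frac1{r_*}$, so
H\"older's inequality yields $\|U(t)f\|_r^q\le\|U(t)f\|_{r_*}^2$.
\end{proof}

It therefore suffices to estimate the endpoint constant.

\section{Invariant retraction and deformed restrictions}\label{s:main}

The group $SL_2(\R)$ acts on space-time by
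\[ (t,x)\mapsto\Big(\frac{g_{11}t+g_{12}}{g_{21}t+g_{22}},\
 \frac x{g_{21}t+g_{22}}\Big), \]
and the retraction $(t,x)\mapsto(t,0)$ commutes with this action. The
operator $U(t-s)$ maps functions on the fibre over $s$ to functions on the
fibre over $t$. We deform the left-hand side of \eqref{e:dual} by a kernel
on the base.

\begin{definition}
For $\Re z>0$ and step functions $F$, $G$, the \emph{deformed restriction
form} is
\[ \cB_z(F,G)=c(z)\iint|t-s|^{z-1}\langle U(t-s)F(s),G(t)\rangle\,ds\,dt,
 \qquad c(z)=\frac{\Gamma(\frac{1+z}2)}{\sqrt\pi\,\Gamma(\frac z2)} . \]
\end{definition}

Since $c(1)=1/\pi$, we have
\begin{equation}\label{e:B1}
 \pi\,\cB_1(F,F)=\Big\|\int U(-s)F(s)\,ds\Big\|_2^2 .
\end{equation}
In terms of the Beta function,
$c(z)=\frac z{2\pi}B(\frac{1+z}2,\frac12)$. Hence
\begin{equation}\label{e:c}
 |c(z)|\le\frac{|z|}{2\pi}B(\tfrac12,\tfrac12)=\frac{|z|}2
 \qquad(\Re z\ge0).
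\end{equation}

\begin{remark}
The following picture explains the normalization; it is not used in the
proofs. If $t=\tan\theta$ and $s=\tan\theta'$, then $|t-s|$ equals
$|\sin(\theta-\theta')|$ up to conformal factors. The function
$c(\nu)|\sin(\theta-\theta')|^{\nu-1}$ is a probability kernel on
$\R/\pi\Z$. It is the Berezin kernel of the real form
$\R P^1\subset\C P^1$, composed with the involution $s\mapsto-1/s$. As
$\nu\to\infty$ it concentrates on the pairs $\theta'=\theta+\pi/2$. These
are the pairs of times which the lens transform relates by the Fourier
transform.
\end{remark}

\begin{proposition}\label{p:near}
For step functions $F$, $G$, the function $z\mapsto\cB_z(F,G)$ is
holomorphic for $\Re z>0$ and extends continuously to $\Re z\ge0$. It is
bounded by a multiple of $1+|z|$ in each strip $0\le\Re z\le\nu$, and
\[ |\cB_z(F,G)|\le\|F\|_{(0)}\|G\|_{(0)}\qquad\text{if }\Re z=0. \]
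\end{proposition}

\begin{proof}
The functions $f(s)=U(-s)F(s)$ and $g(t)=U(-t)G(t)$ are bounded and
compactly supported, with values in $L^2(\R^d)$, and the scalar product in
the definition equals $\langle f(s),g(t)\rangle$. This gives holomorphy
and, by \eqref{e:c}, the growth bound for $\frac12\le\Re z\le\nu$.

Let $\tilde f(\tau)=\int e^{-is\tau}f(s)\,ds$. For $0<\Re z<1$ the Fourier
transform of $|t|^{z-1}$ is
$2^z\sqrt\pi\,\Gamma(\frac z2)\Gamma(\frac{1-z}2)^{-1}|\tau|^{-z}$, so that
\[ \cB_z(F,G)=\frac{2^z\,\Gamma(\frac{1+z}2)}{\Gamma(\frac{1-z}2)}\cdot
 \frac1{2\pi}\int_\R|\tau|^{-z}
 \langle\tilde f(\tau),\tilde g(\tau)\rangle\,d\tau . \]
The function $\langle\tilde f,\tilde g\rangle$ lies in $L^1\cap L^\infty$,
so the integral is bounded and continuous for $0\le\Re z\le\frac12$. By
Stirling's formula, the factor in front is $O((1+|z|)^{1/2})$ there. On the
imaginary axis this factor has modulus one, and Plancherel's theorem gives
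the last assertion.
\end{proof}

We now turn to large values of the parameter. Fix $z$ with
\[ \Re z=\nu,\qquad 1\le\nu\le\tfrac d2-1, \]
and put $\sigma=1/(8\nu)$. For $j\in\Z$ define
\[ \Lambda_j(F,G)=\iint_{2^j\le|t-s|<2^{j+1}}|t-s|^{z-1}
 \langle U(t-s)F(s),G(t)\rangle\,ds\,dt , \]
so that $\cB_z=c(z)\sum_j\Lambda_j$.

\begin{lemma}\label{l:dyadic}
For all $j\in\Z$ and $\sigma_1,\sigma_2\in\{\sigma,-\sigma\}$,
\[ |\Lambda_j(F,G)|\le C\beta(\nu)\,2^{-j(\sigma_1+\sigma_2)/2}\,
 \|F\|_{(\nu+\sigma_1)}\|G\|_{(\nu+\sigma_2)} . \]
\end{lemma}

\begin{proof}
Let $|\mu-\nu|\le1$. Since $|(\log\beta)'|\le3$ on $[0,d/2]$, we have
$\beta(\mu)\le e^3\beta(\nu)$. Lemma~\ref{l:fibre} and Young's inequality
in the time variable give
\begin{equation}\label{e:diag}
 |\Lambda_j(F,G)|\le2e^3\beta(\nu)\,2^{j(\nu-\mu)}
 \|F\|_{(\mu)}\|G\|_{(\mu)} .
\end{equation}
With $\mu=\nu\pm\sigma$ this proves the lemma for $\sigma_1=\sigma_2$.

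For opposite signs we interpolate, with a very small weight, against a
crude bound. Fix $t$, and apply \eqref{e:L4} to $|t-s|^{z-1}F(s)$
restricted to $2^j\le|t-s|<2^{j+1}$. Together with H\"older's inequality,
this yields
\begin{multline*}
 \bigg\|\int_{2^j\le|t-s|<2^{j+1}}|t-s|^{z-1}U(-s)F(s)\,ds\bigg\|_2\\
 \le C\,2^{(j+1)(\nu-1)}2^{j/4}
 \bigg(\int_{|t-s|<2^{j+1}}\|F(s)\|_{a(1/2)}^2\,ds\bigg)^{1/2}.
\end{multline*}
We pair with $U(-t)G(t)$, and use the Cauchy--Schwarz inequality in $t$ and
Fubini's theorem. The result is
\begin{equation}\label{e:off}
 |\Lambda_j(F,G)|\le C\,2^\nu\,2^{j(\nu-1/4)}\|F\|_{(1/2)}\|G\|_{(0)} .
\end{equation}

Now put
\[ \vartheta=\frac1{2\nu}=4\sigma,\qquad
 \mu=\frac{\nu-\sigma}{1-\vartheta}. \]
Then $\mu-\nu=(\frac12-\sigma)/(1-\vartheta)$ lies in $(0,1)$. Interpolate
\eqref{e:diag}, with weight $1-\vartheta$, and \eqref{e:off}, with weight
$\vartheta$. The indices of the two norms become
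\[ (1-\vartheta)\mu+\tfrac\vartheta2=\nu+\sigma,\qquad
 (1-\vartheta)\mu=\nu-\sigma . \]
The exponent of $2^j$ becomes
$(1-\vartheta)(\nu-\mu)+\vartheta(\nu-\frac14)=0$. The constant is at most
\[ C\beta(\nu)^{1-\vartheta}2^{\nu\vartheta}
 \le C\,(4\pi e)^{1/2}\beta(\nu), \]
because $\beta(\nu)\ge(2\pi e)^{-\nu}$. This is the case
$(\sigma_1,\sigma_2)=(\sigma,-\sigma)$. The remaining case follows by
exchanging the roles of $s$ and $t$.
\end{proof}

\begin{proposition}\label{p:far}
If $\Re z=\nu$ and $1\le\nu\le\frac d2-1$, then
\[ |\cB_z(F,G)|\le C\,|z|\,d\,\nu^2\beta(\nu)\,
 \|F\|_{(\nu)}\|G\|_{(\nu)} . \]
\end{proposition}

\begin{proof}
Write $a=a(\nu)$. For $k\in\Z$, let $\lambda_k(t)$ be the value at $2^k$ of
the decreasing rearrangement of $|F(t)|$, and let $F_k$ be the restriction
of $F$ to the set where $\lambda_{k+1}(t)<|F|\le\lambda_k(t)$. Then
$F=\sum_kF_k$ is a finite sum of step functions, and $F_k(t)$ is supported
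in a set of measure at most $2^{k+1}$.

Put $c_k(t)=2^{k/a}\lambda_k(t)$ and $b_k=\|c_k\|_{L^2(\R)}$. Since the
rearrangement is decreasing, $\sum_kc_k(t)^a\le2\|F(t)\|_a^a$. As
$1\le a\le2$, it follows that
\begin{equation}\label{e:atoms}
 \sum_kb_k^2\le4\|F\|_{(\nu)}^2 .
\end{equation}
The bounds on the size and on the support of $F_k$ give
\[ \|F_k\|_{(\nu\pm\sigma)}\le2\cdot2^{\pm k\sigma/d}\,b_k . \]
Decompose $G=\sum_lG_l$ in the same way, with numbers $b_l'$.
Lemma~\ref{l:dyadic} yields
\[ |\Lambda_j(F_k,G_l)|\le C\beta(\nu)\,
 2^{\sigma_1(k/d-j/2)}\,2^{\sigma_2(l/d-j/2)}\,b_kb_l' . \]
Choosing the signs which make both exponents non-positive, we obtain
\[ \sum_j|\Lambda_j(F,G)|\le C\beta(\nu)\sum_j
 \Big(\sum_km_{jk}b_k\Big)\Big(\sum_lm_{jl}b_l'\Big),
 \qquad m_{jk}=2^{-\sigma|k/d-j/2|}. \]
Summing geometric series, we find $\sum_km_{jk}\le Cd/\sigma$ and
$\sum_jm_{jk}\le C/\sigma$. By Schur's test, the square of the norm of the
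matrix $(m_{jk})$ on $\ell^2(\Z)$ is at most $Cd/\sigma^2$, which is a
constant multiple of $d\nu^2$. The assertion now follows from
\eqref{e:atoms} and \eqref{e:c}.
\end{proof}

It remains to pass from large $\nu$ back to $\nu=1$.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that, whenever
$1<\nu\le\frac d2-1$,
\begin{equation}\label{e:nu}
 S_d(2)^2\le\frac1{2e}\,\big(Cd\nu^3\big)^{1/\nu}\exp\frac{4\nu^2}{3d^2}.
\end{equation}
Consequently, for all sufficiently large $d$, every signature of $\Delta$
and all $2\le q<\infty$,
\[ \frac1{2e}\le G_d(q)^q\le S_d(q)^q\le\frac1{2e}\,e^{5\eta_d}. \]
\end{theorem}

\begin{proof}
Let $F$ be a step function with $\|F\|_{(1)}=1$, and put
$N(t)=\|F(t)\|_{a(1)}$. Define
\[ F_z=N\,\Big(\frac{|F|}N\Big)^{a(1)\,(\frac12+\frac zd)}\,\frac F{|F|}, \]
with $F_z=0$ where $F=0$. Then $F_1=F$, and $\|F_z(t)\|_{a(\Re z)}=N(t)$
for $0\le\Re z\le\nu$. Hence $\|F_z\|_{(\Re z)}=1$. Moreover, $F_z$ is a
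finite sum of terms $e^{\lambda z}\Phi$, with $\lambda$ real and $\Phi$ a
step function. By Proposition~\ref{p:near}, the function
\[ \varphi(z)=\frac{\cB_z(F_z,F_{\bar z})}{1+z/\nu} \]
is therefore bounded and continuous on the strip $0\le\Re z\le\nu$ and
holomorphic in its interior, and $|\varphi|\le1$ on the line $\Re z=0$.

On the line $\Re z=\nu$ we have $|z|/|1+z/\nu|\le\nu$, so
Proposition~\ref{p:far} gives $|\varphi|\le Cd\nu^3\beta(\nu)$. The three
lines theorem and \eqref{e:B1} now imply
\[ \Big\|\int U(-s)F(s)\,ds\Big\|_2^2=\pi\Big(1+\frac1\nu\Big)\varphi(1)
 \le\pi\,e^{1/\nu}\big(Cd\nu^3\beta(\nu)\big)^{1/\nu}. \]
Since $\pi\beta(\nu)^{1/\nu}=\frac1{2e}\exp(4\nu^2/3d^2)$, this proves
\eqref{e:nu}.

For large $d$ we may take $\nu=(d^2\log d)^{1/3}$. Then $\nu^2/d^2=\eta_d$
and
\[ \frac{\log(Cd\nu^3)}\nu=\frac{3\log d+\log\log d+\log C}\nu
 =(3+o(1))\,\eta_d . \]
As $3+\frac43<5$, the second assertion follows from Lemma~\ref{l:red}.
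\end{proof}

\begin{remark}
The two error factors in \eqref{e:nu} have different origins. The first
comes from the integration over the base, and the second from the cubic
term in Beckner's constant. Balancing them produces the exponent $2/3$. We
do not claim that this rate is optimal; the conjectures predict that there
is no error at all for $q=r$.
\end{remark}

\section{Asymptotic constants: the conformal case}\label{s:cone}

From now on $\Delta$ is the ordinary Laplacian. Let $m\ge0$,
$\tau(\xi)=(m^2+|\xi|^2)^{1/2}$ and $q=2\frac{d+1}{d-1}$. For
\[ u(t,x)=\int_{\R^d}e^{i(x\cdot\xi+t\tau)}g(\xi)\,\frac{d\xi}\tau , \]
let $W_d(m)$ be the best constant in
\begin{equation}\label{e:wave}
 \|u\|_{L^q(\R^{1+d})}^2\le(2\pi)^d\,W_d(m)\int|g|^2\,\frac{d\xi}\tau .
\end{equation}
The case $m=0$ is the light cone. There Foschi \cite{Fo} proved that
$g=e^{-|\xi|}$ is a maximizer for $d=2,3$, and the same is conjectured for
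all $d$. The case $m>0$ is the hyperboloid.

We reduce \eqref{e:wave} to the paraboloid in one dimension less. Slicing a
cone for this purpose is a familiar device, cf.~\cite{Ni}. What we need is
that the loss tends to zero.

\begin{lemma}\label{l:slice}
For $d\ge4$ and $m\ge0$,
\[ W_d(m)\le\ell\big(\tfrac2{d+1}\big)\,\big(2S_{d-1}(q)^q\big)^{2/q}. \]
\end{lemma}

\begin{proof}
Write $\xi=(\zeta,\xi_d)$ and $x=(y,x_d)$, and put
\[ k=\tau+\xi_d,\qquad v=\tfrac12(t+x_d),\qquad s=\tfrac12(t-x_d). \]
Then $d\xi/\tau=dk\,d\zeta/k$, $dt\,dx_d=2\,dv\,ds$ and
$\tau-\xi_d=(m^2+|\zeta|^2)/k$. For $g$ in a dense class it follows that
\[ u=\int_0^\infty e^{ikv}u_k(s,y)\,\frac{dk}k,\qquad
 u_k=e^{ism^2/k}\int_{\R^{d-1}}e^{iy\cdot\zeta+is|\zeta|^2/k}
 g(k,\zeta)\,d\zeta . \]
The pair $(q,q)$ is admissible in dimension $d-1$. Rescaling the time by
$k$ and using Plancherel's theorem, we get
\[ \|u_k\|_q^2\le k^{2/q}\,S_{d-1}(q)^2\,(2\pi)^{d-1}\|g(k,\cdot)\|_2^2 . \]
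Apply \eqref{e:Lieb} in the variable $v$, with
$\alpha=1-\frac2q=\frac2{d+1}$, and then Minkowski's inequality in
$L^{q/2}(ds\,dy)$. This gives
\[ \|u\|_q^2\le2^{2/q}\,2\pi\,\ell(\alpha)
 \int_0^\infty k^{\alpha-2}\|u_k\|_q^2\,dk . \]
Since $\alpha-2+\frac2q=-1$, the assertion follows.
\end{proof}

\begin{lemma}\label{l:Foschi}
For $m=0$ and $g=e^{-|\xi|}$, equality holds in \eqref{e:wave} with
$W_d(0)$ replaced by
\[ E_d=\frac{2\pi}{d-1}\,\big(\pi|\Sp^d|\big)^{-2/(d+1)} . \]
Moreover, $W_d(m)\ge E_d$ for every $m\ge0$.
\end{lemma}

\begin{proof}
Put $\kappa=|\Sp^{d-1}|\,\Gamma(d-1)$. Then
$\int|g|^2d\xi/|\xi|=2^{1-d}\kappa$ and
\[ u=\kappa\,\big(|x|^2+(1-it)^2\big)^{-(d-1)/2} . \]
Substitute $t\pm|x|=\tan\frac{T\pm R}2$, where $0<R<\pi$ and $|T|<\pi-R$,
and let $P=\cos\frac{T+R}2\cos\frac{T-R}2$. Then
\[ |u|^q=\kappa^qP^{d+1},\qquad |x|=\frac{\sin R}{2P},\qquad
 dt\,d|x|=\frac{dT\,dR}{4P^2}. \]
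Therefore
\[ \|u\|_q^q=\frac{\kappa^q|\Sp^{d-1}|}{2^{d+1}}
 \int_0^\pi2(\pi-R)\sin^{d-1}R\,dR=\frac{\kappa^q\,\pi|\Sp^d|}{2^{d+1}} . \]
The quotient of $\|u\|_q^2$ and $\int|g|^2d\xi/|\xi|$ is thus
$\kappa(\pi|\Sp^d|)^{1-2/(d+1)}$. Since
$\kappa|\Sp^d|=2(2\pi)^d/(d-1)$, it equals $(2\pi)^dE_d$.

By scaling, $W_d(m)$ has the same value for all $m>0$. Keep $g=e^{-|\xi|}$
and let $m\to0$ in \eqref{e:wave}. Dominated convergence and Fatou's lemma
give $W_d(m)\ge E_d$.
\end{proof}

\begin{theorem}\label{t:cone}
Uniformly in $m\ge0$, as $d\to\infty$,
\[ \frac1e\Big(1-O\Big(\frac{\log d}d\Big)\Big)\le E_d\le W_d(m)
 \le\frac1e\big(1+O(\eta_d)\big). \]
\end{theorem}

\begin{proof}
Stirling's formula gives
$|\Sp^d|^{-2/(d+1)}=\frac d{2\pi e}(1+O(\log d/d))$, so the lower bounds
follow from Lemma~\ref{l:Foschi}. For the upper bound, combine
Lemma~\ref{l:slice} with Theorem~\ref{t:main}, and note that
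$\ell(\frac2{d+1})$ and $2/q$ are both $1+O(1/d)$.
\end{proof}

\section{Examples}\label{s:ex}

We first compare the result with the classical argument.

\begin{example}\label{ex:Stein}
Let $q=r$ and $\nu=\frac d2+1$. On the line $\Re z=\nu$, the size of the
Schr\"odinger kernel and \eqref{e:c} give
\[ |\cB_z(F,G)|\le\tfrac12|z|\,(4\pi)^{-d/2}\|F\|_{L^1}\|G\|_{L^1} . \]
Repeating the proof of Theorem~\ref{t:main} with
$F_z=|F|^{q'(\frac12+\frac z{d+2})}F/|F|$, we obtain
\[ S_d(q)^2\le\pi\Big(1+\frac1\nu\Big)
 \Big(\frac\nu2\,(4\pi)^{-d/2}\Big)^{1/\nu}\longrightarrow\frac14 . \]
This is the proof of \cite{St,Ste} with its constants recorded. The true
limit is $\frac1{2e}$.
\end{example}

\begin{example}\label{ex:sphere}
Let $r=2d/(d-2)$, and let $R_d$ be the best constant in
\[ \|\mathcal Eg\|_r^2\le R_d\,\|g\|_{L^2(\Sp^{d-1})}^2,\qquad
 \mathcal Eg(x)=(2\pi)^{-d/2}\int_{\Sp^{d-1}}e^{ix\cdot\omega}
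 g(\omega)\,d\omega . \]
We claim that $R_d=\frac1{2\pi e}(1+O(\eta_d))$, and that constant
functions attain this value up to the same error.

For the upper bound let $g$ be continuous and $0\ne\phi\in C_c^\infty(\R)$.
Let $f_\delta$ have the unitary Fourier transform
$g(\xi/|\xi|)\,\phi((|\xi|^2-1)/\delta)$. As $\delta\to0$,
\[ \tfrac2\delta\|f_\delta\|_2^2\to\|\phi\|_2^2\|g\|_2^2,\qquad
 \tfrac2\delta\,e^{it/\delta}\,U(t/\delta)f_\delta(x)\to
 \mathcal Eg(x)\int e^{-it\lambda}\phi(\lambda)\,d\lambda \]
pointwise. Insert this into \eqref{e:Str} with $q=2$. Fatou's lemma and
Plancherel's theorem give $\pi R_d\le S_d(2)^2$, and
Theorem~\ref{t:main} applies.

For $g=1$ we have $\mathcal Eg=|x|^{-n}J_n(|x|)$ with $n=\frac d2-1$, and
$nr=d$. Hence
\[ \frac{\|\mathcal E1\|_r^2}{\|1\|_2^2}=|\Sp^{d-1}|^{-2/d}
 \bigg(\int_0^\infty|J_n(\rho)|^r\,\frac{d\rho}\rho\bigg)^{2/r}. \]
It is classical that $\int_0^\infty J_n^2\,d\rho/\rho=1/(2n)$. For $n\ge1$
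one has $|J_n(\rho)|\le\min(\rho,\rho^{-1/3})$, the second bound being due
to Landau \cite{La}. Thus $\int_0^\infty|J_n|\,d\rho/\rho\le4$, and
H\"older's inequality yields
\[ \int_0^\infty|J_n|^r\,\frac{d\rho}\rho\ge(d-2)^{1-r}\,4^{2-r}
 =\frac1d\Big(1+O\Big(\frac{\log d}d\Big)\Big). \]
The claim now follows from Stirling's formula. The exponent $r$ exceeds the
Stein--Tomas exponent $2\frac{d+1}{d-1}$ by $O(d^{-2})$. Our argument does
not reach the Stein--Tomas exponent itself.
\end{example}

\begin{example}
Tensor powers turn Theorem~\ref{t:main} into an exact inequality in every
dimension $d\ge1$. Let $f$ be a Schwartz function with $\|f\|_2=1$, and put
\[ h(t)=-\int|U(t)f|^2\log|U(t)f|^2\,dx . \]
For an admissible pair with $q<\infty$, Jensen's inequality gives
$\|U(t)f\|_r^q\ge e^{-2h(t)/d}$. The quantity $h(t)/d$ is unchanged if $f$
is replaced by $f^{\otimes k}$ and $d$ by $kd$. Letting $k\to\infty$ we
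obtain
\[ \int_\R e^{-2h(t)/d}\,dt\le\frac1{2e}. \]
The standard Gaussian has $h(t)=\frac d2\log(\pi e(1+4t^2))$, and gives
equality.
\end{example}

\end{document}
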